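\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Stable singularities and inflation in scalar-tensor $\sigma$-cosmologies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, without symmetry assumptions, that scalar-tensor $\sigma$-models with curved targets form stable big bang singularities in the Einstein frame. A subcritical Kasner solution is nonlinearly stable if $q_{\max}+\Lambda v<1$, where $q_{\max}$ is its largest exponent, $v$ is the speed of the wavemap and $\Lambda$ is the growth rate of Jacobi fields on the target. For hyperbolic targets it is nonlinearly unstable if the inequality is reversed. In the original frame and in four dimensions, a positive kinetic term limits inflation in these solutions to one e-fold, up to a small error. Suitable indefinite kinetic terms give infinitely many e-folds for open sets of inhomogeneous data.
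\end{abstract}

\section{Scalar-tensor $\sigma$-models}

Consider a spacetime $(\mathcal M^m,g)$, $m=d+1\ge4$, and a smooth map $\phi$ from it to a manifold $\mathcal N^n$ which carries a symmetric tensor $h$ and functions $A>0$ and $B$. The action is that of Cotsakis and Miritzis \cite{CM},
\begin{equation}
S=\int_{\mathcal M}\big(A(\phi)R-B(\phi)\,\mathrm{tr}_g\,\phi^*h\big)\,dv_g .
\end{equation}
Put
\begin{equation}\label{conf}
f=-\frac{\ln A}{d-1},\qquad g=e^{2f}\tilde g,\qquad \pi=d(d-1)\,\dd f\otimes\dd f+\frac BA\,h .
\end{equation}
Up to a divergence the Lagrangian becomes $\tilde R-\mathrm{tr}_{\tilde g}\phi^*\pi$ \cite{CM,DEF}, with field equations
\begin{equation}\label{EW}
\mathrm{Ric}(\tilde g)=\phi^*\pi,\qquad \mathrm{tr}_{\tilde g}\nabla\dd\phi=0 .
\end{equation}
We assume throughout that \emph{$\pi$ is a complete Riemannian metric, and that its curvature tensor $\Rm$ and each covariant derivative of $\Rm$ are bounded}. The model is called \emph{positive} if $Bh$ is itself Riemannian, as in \cite{CM}.

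On $(0,\infty)\times\mathbb T^d$ the system has the Kasner solutions
\begin{equation}\label{Kas}
\tilde g=-\dd t^2+\sum_I t^{2q_I}(\dd x^I)^2,\qquad \phi=\ell(\ln t),\qquad \sum q_I=1,\qquad \sum q_I^2=1-v^2,
\end{equation}
where $\ell$ is a geodesic of $\pi$ with speed $v$. They are \emph{subcritical} \cite{DHS} if $q_I+q_J-q_L<1$ whenever $I\ne J$. The flat FRW model in four dimensions has $q_I=1/3$ and $v^2=2/3$. Its energy density is $1/(3t^2)$ for every coupling $A$, so the critical points from which inflation is inferred in \cite{CM} do not occur. Inflation has to be sought in the metric $g$, and its robustness depends on the behaviour of inhomogeneous solutions as $t\to0$.

The target enters this problem through one number. Let $\Lambda$ be the infimum of the $\lambda\ge0$ for which there is a $C$ such that
\[
|J(\tau)|+|\dot J(\tau)|\le Ce^{\lambda|\tau|}\big(|J(0)|+|\dot J(0)|\big)
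\]
for all Jacobi fields $J$ along all unit speed geodesics of $\pi$. The Jacobi equation gives $\Lambda\le\kappa$ if the sectional curvatures lie in $[-\kappa^2,\kappa^2]$, and $\Lambda=\kappa$ for constant curvature $-\kappa^2$. It gives $\Lambda=0$ for flat spaces, compact symmetric spaces and their products.

We shall prove that quiescent singularities form under a condition involving $\Lambda$ (Theorem 1), that the condition is sharp for hyperbolic targets (Theorem 2), and then determine how much the resulting solutions inflate (Theorem 3).

\section{$\sigma$-Singularities}

Let $\Sigma$ be a closed $d$-manifold with a fixed volume form and a global frame $\partial_1,\dots,\partial_d$, not necessarily commuting. Every closed orientable 3-manifold has such a frame. We use the gauge of Fournodavlos, Rodnianski and Speck \cite{FRS},
\begin{equation}\label{gauge}
\tilde g=-N^2\dd t^2+g_t,\qquad \mathrm{tr}\,k=1/t,\qquad k=\partial_tg_t/2N .
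\end{equation}
Smooth data for (\ref{EW}) have a unique maximal globally hyperbolic development \cite{CB}. Near a compact slice of constant positive mean curvature the gauge exists and is unique by the implicit function theorem, because the linearized mean curvature operator is the Laplacian minus a positive function.

Write $'=t\partial_t$. Let $e_I=e_I^i\partial_i$ be $t$ times a Fermi transported orthonormal frame of the slices. It is orthonormal for $t^{-2}g_t$, and $\gamma_{IJL}=\langle\nabla_{e_I}e_J,e_L\rangle$ and $\Delta$ refer to this rescaled metric. Let $K_{IJ}$ be the components of $tk$ in the unit frame $e_I/t$, and let $q_I$ be the eigenvalues of $K$.

We suppose that $\phi^*T\mathcal N$ has a global orthonormal frame on the initial slice, as it does if $\phi$ is homotopic to a constant, and we transport this frame in parallel along $\partial_t$. The pulled back connection is then $\partial_i+\Gamma_i$. Set
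\begin{gather*}
\Psi=N^{-1}\phi',\qquad J_i=\dd\phi(\partial_i),\qquad P_I=e_I^iJ_i,\qquad \Omega_I=e_I^i\Gamma_i,\\
\nu=N-1,\qquad u_I=e_IN,\qquad W=|K|^2+|\Psi|^2 .
\end{gather*}
With $*$ denoting contractions with constant coefficients, the $d+1$ form of (\ref{EW}) is
\begin{align}
e_I'&=e_I-NK_{IJ}e_J,\label{e}\\
\gamma_{IJL}'&=e_J(NK_{IL})-e_L(NK_{IJ})+\gamma_{IJL}+NK*\gamma,\label{ga}\\
K_{IJ}'&=-Ne_L\gamma_{IJL}+Ne_I\gamma_{LJL}+e_Iu_J-\nu K_{IJ}+N\gamma*\gamma+\gamma*u+NP_I\cdot P_J,\label{K}\\
\Psi'&=Ne_IP_I-\nu\Psi+u_IP_I+N\Omega_IP_I+N\gamma*P,\label{Psi}\\
J_i'&=(\partial_i+\Gamma_i)(N\Psi),\qquad \Gamma_i'=N\Rm(\Psi,J_i).\label{J}
\end{align}
The last line consists of the torsion and curvature identities of the pulled back connection. Together with (\ref{e}) it gives
\begin{equation}\label{P}
\begin{aligned}
P_I'&=Ne_I\Psi+u_I\Psi+N\Omega_I\Psi+P_I-NK_{IJ}P_J,\\
\Omega_I'&=N\Rm(\Psi,P_I)+\Omega_I-NK_{IJ}\Omega_J .
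\end{aligned}
\end{equation}
The constraints and the trace of (\ref{K}) read
\begin{gather}
e_IK_{IJ}=\gamma*K+\Psi\cdot P_J,\qquad W=1+2e_L\gamma_{IIL}+\gamma*\gamma-|P|^2,\label{con}\\
\Delta\nu=e_Iu_I+\gamma*u=W\nu+W-1 .\label{lapse}
\end{gather}
The structure coefficients $c_{IJL}=\gamma_{IJL}-\gamma_{JIL}$ determine $\gamma$ linearly. Differentiating $[e_I,e_J]=c_{IJL}e_L$ gives the precise form of (\ref{ga}),
\begin{equation}\label{c}
c_{IJL}'=c_{IJL}-N(K_{IM}c_{MJL}+K_{JM}c_{IML}-K_{LM}c_{IJM})+e_J(NK_{IL})-e_I(NK_{JL}).
\end{equation}

On a curved target $J$ can grow like a power of $1/t$. Each further derivative of $\Rm\circ\phi$ then costs another such power, and we build this loss into the norms. Fix $\delta>0$ and $\mu$ with $3\delta\le\mu<1-5\delta$, and put $b_I^i=t^{-\mu-\delta}e_I^i$. Let $\|\cdot\|$ be the $L^2$ norm and let $\partial^sF$ be the family of all ordered $s$-fold derivatives of $F$. Define
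\begin{align*}
E^2&=\|\partial^s(b,P,\Omega,K,\Psi)\|^2+\tfrac12\|\partial^s\gamma\|^2+\|\partial^{s-1}(J,\Gamma)\|^2,\\
\D(t)&=t^{-2\delta}\|(b,\gamma)\|_\infty+t^{\mu-\delta}\|(\partial K,\partial\Psi,J,\Gamma)\|_\infty+t^{\mu s}E .
\end{align*}
We assume that, everywhere on the initial slice $t=t_0$,
\begin{equation}\label{H}
\begin{gathered}
q_I+q_J-q_L\le1-5\delta\quad(I\ne J),\qquad q_I\le1-\mu-5\delta,\\
\Lambda|\Psi|\le\mu-3\delta,\qquad \D(t_0)\le t_0^\delta .
\end{gathered}
\end{equation}

Suppose that the solution exists on $(t_-,t_0]$ with $\D\le1$. We shall show that $\D\lesssim t^\delta$ there. Constants in $\lesssim$, $O(\cdot)$ and $C$ may depend on $s,\mu,\delta$, the framed manifold $\Sigma$ and the target, but not on $t_0$, $t_-$ or the solution. Constants called $C_*$ are also independent of $s$. We choose $s$ large first and $t_0$ small afterwards.

\paragraph{Products.}
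We use the Gagliardo--Nirenberg and Moser inequalities (see \cite{Tay}),
\begin{gather*}
\|F\|_{C^j}\lesssim\|F\|_\infty^{1-\vartheta}\|F\|_{H^s}^{\vartheta}\quad\Big(\vartheta=\frac{j}{s-d/2}<1\Big),\qquad
\|F\|_{H^j}\lesssim\|F\|^{1-j/l}\|F\|_{H^l}^{j/l}\quad(j\le l),\\
\|\partial^{j_1}F_1\cdots\partial^{j_r}F_r\|\lesssim\sum_i\|F_i\|_{H^{j_1+\dots+j_r}}\prod_{l\ne i}\|F_l\|_\infty .
\end{gather*}
Take $s$ so large that $1+d/2\le\delta(s-d/2)$. For $0\le\rho\le1$ and $j\le3$ the first inequality yields
\begin{equation}\label{int}
\|F\|_\infty\lesssim t^\rho,\quad\|F\|_{H^s}\lesssim t^{-\mu s}\quad\Longrightarrow\quad\|F\|_{C^j}\lesssim t^{\rho-j(\mu+\delta)} .
\end{equation}
A function with $\|F\|_{H^s}\lesssim t^{-\mu s}$ will be called \emph{tame} if $|F|\lesssim1$ and $|\partial F|\lesssim t^{\delta-\mu}$, and \emph{small} if $|F|\lesssim t^{2\delta}$. Small functions are tame by (\ref{int}), and products of tame functions are tame. By interpolation, a tame $F$ and the pair $\theta=(J,\Gamma)$ satisfy
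\[
\|F\|_{H^j}+\|\theta\|_{H^{j-1}}\lesssim t^{-\mu j},\qquad 1\le j\le s .
\]

Let a hat denote one fixed $s$-fold derivative, and let $\simeq$ denote equality up to terms of $L^2$ norm $O(t^{\delta-\mu s})$. For tame $F$ and $G$,
\begin{equation}\label{rules}
\widehat{FG}\simeq F\hat G+G\hat F,\qquad \widehat{Ge_IF}\simeq Ge_I\hat F,\qquad \partial^{s-1}(F\theta)\simeq F\,\partial^{s-1}\theta .
\end{equation}
Indeed $b$ is small, and Moser's inequality bounds the three remainders by
\begin{gather*}
\|\partial F\|_\infty\|G\|_{H^{s-1}}+\|\partial G\|_\infty\|F\|_{H^{s-1}},\qquad
t^{\mu+\delta}\big(\|Gb\|_{C^1}\|F\|_{H^s}+\|Gb\|_{H^s}\|\partial F\|_\infty\big),\\
\|\partial F\|_\infty\|\theta\|_{H^{s-2}}+\|F\|_{H^{s-1}}\|\theta\|_\infty .
\end{gather*}
Moreover $F\hat G\simeq0$ if $F$ is small, and the vector fields $Ge_I$ have divergence $O(t^{2\delta})$.

The components of $\Rm$ along $\phi$ are tame. To see this, note that those of $\nabla^j\Rm$ obey $\partial(\nabla^j\Rm)=J*\nabla^{j+1}\Rm+\Gamma*\nabla^j\Rm$. Hence $|\partial\Rm|\lesssim t^{\delta-\mu}$, and $\partial^s\Rm$ is a sum of bounded multiples of products $\partial^{j_1}\theta\cdots\partial^{j_r}\theta$ with $j_1+\dots+j_r=s-r$. Each product has norm $\lesssim\|\theta\|_\infty^{r-1}\|\theta\|_{H^{s-r}}\lesssim t^{-\mu s}$.

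\paragraph{The lapse.}
Since $(P,\Omega)=t^{\mu+\delta}b\,\theta=O(t^{4\delta})$, the quantities $b,\gamma,P,\Omega$ are small. By (\ref{con}) and (\ref{int}), $W=1+O(t^{4\delta})$, so $K$ and $\Psi$ are tame. The maximum principle applied to (\ref{lapse}) gives $\nu=O(t^{4\delta})$. In particular $N$ and $W$ lie in $[1/2,2]$.

Let $Y=\|\partial^s(\nu,u)\|$ and $y=\max(1,t^{\mu s}Y)$. Then $\nu/y$ is small, and by (\ref{int}) so is $u/y$. Applying (\ref{rules}) we find, up to errors of norm $O(yt^{\delta-\mu s})$,
\begin{equation}\label{laptop}
e_I\hat u_I=W\hat\nu+2(K\cdot\hat K+\Psi\cdot\hat\Psi),\qquad \hat u_I=e_I\hat\nu .
\end{equation}
Multiply the first equation by $\hat\nu$, integrate by parts, use the second, and sum over all $s$-fold derivatives. This gives
\[
Y^2\le C_*EY+Cyt^{\delta-\mu s}Y+Ct^{2\delta}Y^2 .
\]
As $yt^{\delta-\mu s}\le t^{\delta-\mu s}+t^\delta Y$, it follows for small $t_0$ that
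\begin{equation}\label{Y}
Y\le C_*E+Ct^{\delta-\mu s}.
\end{equation}
Thus $\nu$ and $u$ are small and $N$ is tame.

\paragraph{The metric.}
Each term on the right of (\ref{K}) and (\ref{Psi}) is a tame multiple of $\nu$, of $e_I$ applied to a small function, or of a product of two small functions. Therefore (\ref{int}) gives
\begin{equation}\label{low}
|\nu|+|P|+|W-1|+|K'|+|\Psi'|\lesssim t^{4\delta},\qquad |\partial N|+|\partial K'|+|\partial\Psi'|\lesssim t^{3\delta-\mu}.
\end{equation}
Integrating from $t_0$, and using $\mu\ge3\delta$, we get $|\partial K|+|\partial\Psi|\lesssim t^{2\delta-\mu}$. We also see that $NK$ and $N\Psi$ stay within $O(t_0^{4\delta})$ of $K(t_0)$ and $\Psi(t_0)$.

By (\ref{e}) and (\ref{H}) it follows that $|b|'\ge3\delta|b|$, so $|b|\le t^{3\delta}$. The bracket in (\ref{c}) is a symmetric operator on tensors skew in $I,J$, with eigenvalues $q_I+q_J-q_L$, $I\ne J$. The last two terms of (\ref{c}) are $O(t^{5\delta})$. Hence $|c|'\ge4\delta|c|-Ct^{5\delta}$, which integrates to $|\gamma|\lesssim|c|\lesssim t^{3\delta}$.

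\paragraph{The wavemap.}
Put $Z_i=(\partial_i+\Gamma_i)\Psi$ and $w=N\Psi$. By (\ref{J}) and (\ref{low}), along each worldline $x=\mathrm{const}$,
\begin{equation}\label{Jac}
J_i'=Z_i+O(t^{3\delta-\mu}),\qquad Z_i'=\Rm(w,J_i)w+O(t^{3\delta-\mu}).
\end{equation}
The homogeneous part is the Jacobi system along the curve $\phi(\cdot,x)$, parametrized by $\ln t$. The velocity $w$ of this curve, in a parallel frame, is within $\eta=O(t_0^{4\delta})$ of the constant $w_0=\Psi(t_0,x)$. We claim that the propagator over any parameter interval of length $\tau$ has norm $\lesssim e^{(\mu-2\delta)\tau}$.

Along a geodesic of speed $|w_0|$ the norm is at most $C_1e^{(\mu-5\delta/2)\tau}$, with $C_1$ uniform. For speeds so low that $|\Rm(w_0,J)w_0|\le(\delta/2)^2|J|$ this is Gronwall's inequality. The remaining speeds lie in a compact subset of $(0,2]$, and the bound follows by rescaling from the definition of $\Lambda$ and (\ref{H}). Fix $L$ with $C_1+1\le e^{\delta L/2}$.

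On an interval of length $L$, consider the curves which have the same initial point and frame as $\phi(\cdot,x)$, and velocities $w_z=w_0+z(w-w_0)$, $0\le z\le1$, in their own parallel frames. They exist by completeness, and $z=0$ gives a geodesic. As in (\ref{J}), the variation field $X$ and the connection matrix $\Gamma_z$ in the $z$ direction satisfy
\[
X'=w-w_0+\Gamma_zw_z,\qquad \Gamma_z'=\Rm(w_z,X),
\]
with zero initial values. Both are therefore $O(\eta)$. Since $\Rm$ and $\nabla\Rm$ are bounded, the coefficients of the Jacobi systems at $z=0$ and $z=1$ differ by $O(\eta)$, and so do their propagators. For small $t_0$ the propagator at $z=1$ thus has norm at most $C_1e^{(\mu-5\delta/2)L}+1\le e^{(\mu-2\delta)L}$. Iteration proves the claim.

Duhamel's formula for (\ref{Jac}) now gives
\[
|(J,Z)|\lesssim(t_0/t)^{\mu-2\delta}t_0^{2\delta-\mu}+\int_t^{t_0}(t_1/t)^{\mu-2\delta}\,t_1^{3\delta-\mu}\,\frac{\dd t_1}{t_1}\lesssim t^{2\delta-\mu}.
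\]
Integrating (\ref{J}) we obtain $|\Gamma|\lesssim t^{2\delta-\mu}$ as well. The first two terms of $\D$ are therefore $O(t^\delta)$.

\paragraph{The energy.}
Let $U=(b,\gamma,P,\Omega,K,\Psi)$, and let $\mathcal L$ stand for any expression bounded pointwise by $C_*|(\hat U,\hat\nu,\hat u)|$. The bounds on $N,K,\Psi,\Rm$ do not depend on $s$. So (\ref{rules}) turns the field equations into
\begin{gather*}
\hat K_{IJ}'\simeq-Ne_L\hat\gamma_{IJL}+Ne_I\hat\gamma_{LJL}+e_I\hat u_J+\mathcal L,\qquad
\hat\gamma_{IJL}'\simeq Ne_J\hat K_{IL}-Ne_L\hat K_{IJ}+\mathcal L,\\
\hat\Psi'\simeq Ne_I\hat P_I+\mathcal L,\qquad \hat P_I'\simeq Ne_I\hat\Psi+\mathcal L,\qquad
(\hat b,\hat\Omega)'\simeq\mathcal L,\qquad e_I\hat K_{IJ}\simeq\mathcal L .
\end{gather*}
From (\ref{J}) it also gives $\|\partial^{s-1}\theta'\|\le C_*(E+Y)+Ct^{\delta-\mu s}$. As $\gamma_{IJL}$ is skew in $J,L$, the terms of order $s+1$ in the integrand of $\frac12(E^2)'$ are
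\[
-Ne_L(\hat K_{IJ}\hat\gamma_{IJL})+Ne_I(\hat\Psi\cdot\hat P_I)+\hat K_{IJ}\big(Ne_I\hat\gamma_{LJL}+e_I\hat u_J\big).
\]
The first two integrate to $O(t^{2\delta}E^2)$. In the third we integrate by parts and use $e_I\hat K_{IJ}\simeq\mathcal L$. With (\ref{Y}) and Young's inequality we arrive at
\begin{equation}\label{en}
|(E^2)'|\le C_*E^2+Ct^{2\delta-2\mu s}.
\end{equation}
Since $C_*$ is independent of $s$, we may require $2\mu s-2\delta\ge C_*+1$. Integrating $(t^{C_*}E^2)'$ from $t$ to $t_0$ then gives $E\lesssim t^{\delta-\mu s}$. Hence $\D\lesssim t^\delta$, and $\D\le1/2$ if $t_0$ is small.

\paragraph{Continuation.}
Suppose that $t_->0$, and in this paragraph let constants depend on the solution. Because $(\det e)'=(d-N)\det e$, the matrix $e$ is uniformly invertible on $(t_-,t_0]$. Assume inductively that $U,\nu,u$ are bounded in $H^{r-1}$, where $r>s$. Then so are $\partial\nu=e^{-1}u$ and $\theta=e^{-1}(P,\Omega)$, so that $\nu$ and $\Rm$ are bounded in $H^r$. At order $r$, Moser's inequality bounds the remainders in the equations for $U$ and $\nu$ by $C(1+\|(U,u)\|_{H^r})$, and the one in $\hat u_I=e_I\hat\nu$ by $C(1+\|U\|_{H^r})$. The computation following (\ref{laptop}) gives $\|u\|_{H^r}\lesssim1+\|U\|_{H^r}$. The energy identity for $U$ and Gronwall's inequality then bound $\|U\|_{H^r}$, which completes the induction.

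Time derivatives are bounded by differentiating the evolution equations and (\ref{lapse}), and $\phi$ converges as $t\to t_-$ because the target is complete. The solution thus extends smoothly to $t_-$, and by local existence beyond it, with $\D\le1$. By continuity it exists with $\D\le1$ on all of $(0,t_0]$.

Finally, (\ref{EW}) implies the strong energy condition. By Hawking's theorem, past directed timelike curves from the slice $t$ have length at most $d\cdot t$. No point can therefore lie to the past of all the slices. We have proved the following result.

\begin{theorem}
Given $\Sigma$ with its frame, the target, $\mu$ and $\delta$, there are $s$, $C$ and $t_*>0$ with the following property. Let smooth data for (\ref{EW}) have constant mean curvature $1/t_0$, $t_0\le t_*$, and satisfy (\ref{H}). Then the whole past of $\Sigma$ in their maximal development is foliated as in (\ref{gauge}) with $0<t\le t_0$, and $\D\le Ct^\delta$ and (\ref{low}) hold there. In particular $K$ and $\Psi$ converge uniformly as $t\to0$, the limits satisfy $\mathrm{tr}K=|K|^2+|\Psi|^2=1$, and $t^2\tilde R=|P|^2-|\Psi|^2\to-\lim|\Psi|^2$.
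\end{theorem}

For $m=4$, (\ref{H}) makes every $q_I$ positive, so $|K|^2\le q_{\max}<1$ and the curvature blows up everywhere. The data need not be nearly homogeneous. For example, the metric data of (\ref{Kas}), a constant $\phi$ and \emph{any} smooth $\Psi$ of length $v$ solve the constraints. They obey the last condition in (\ref{H}) for small $t_0$ whenever they obey the first three.

When the target is the real line, $\Lambda=0$ and we recover stability in the subcritical range found in \cite{FRS}, following \cite{RS}. The frame formulation, the use of the momentum constraint in the energy and the interpolation between low and high orders come from those papers. Conditions on the data which need no background solution are due to Oude Groeniger, Petersen and Ringstr\"om \cite{OPR}, who also allow a potential. Later work localizes these theorems \cite{BOZ,FG}, refines the asymptotics \cite{FGR}, and adds Maxwell and Vlasov fields \cite{AHS}. In all of it the scalar field is real valued, so that $\Rm$ and $\Gamma$ vanish. To our knowledge Theorem 1 is the first result of this kind for curved targets.

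\section{$\sigma$-Stability}

Let us now perturb a Kasner solution (\ref{Kas}) at a time $t_1$. We use data of constant mean curvature $1/t_1$, which is no restriction because nearby solutions contain such a slice. Call the solution \emph{stable} if, for all $t_1,\eta>0$, all such data sufficiently close to it in $C^\infty$ develop in the gauge (\ref{gauge}) on $(0,t_1]$ and satisfy there
\begin{equation}\label{dev}
|\nu|+|P|+|K(t)-K(t_1)|+|\Psi(t)-\Psi(t_1)|\le\eta .
\end{equation}
Otherwise call it \emph{unstable}.

Suppose first that it is subcritical and that $q_{\max}+\Lambda v<1$. Choose $\mu$ strictly between $\Lambda v$ and $1-q_{\max}$, and then $\delta$ so small that the first three conditions in (\ref{H}) hold strictly. For (\ref{Kas}) we have $|b|\lesssim t^{4\delta}$, and all other entries of $\D$ vanish. So the fourth condition holds strictly for small $t_0$. By Cauchy stability on $[t_0,t_1]$, nearby solutions satisfy (\ref{H}) too. Theorem 1 then gives (\ref{dev}), provided that we choose $t_0^{4\delta}$ small compared with $\eta$ before choosing the neighbourhood.

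Suppose instead that $n\ge2$, that the sectional curvatures of $\pi$ are at most $-\kappa^2$, and that $q_d+\kappa v>1$, where $q_d=q_{\max}$. Then $v>0$ and $q_d<1$. Let the torus have period $2\pi$ and take $t_1$ with $\int_0^{t_1}t^{-q_d}\dd t<1/2$. Keep the metric data and the constant map $\phi=p$, but replace $\Psi=vV_1$ by
\[
\Psi=v\big(V_1\cos\varepsilon\zeta(x^d)+V_2\sin\varepsilon\zeta(x^d)\big).
\]
Here $V_1,V_2$ are orthonormal at $p$, and the smooth function $\zeta$ is $0$ for $|x^d|\le1$ and $1$ for $|x^d-3|\le1$. These data solve the constraints exactly and tend to the Kasner data as $\varepsilon\to0$. We show that for a small fixed $\eta$ they violate (\ref{dev}) for every small $\varepsilon>0$.

Assume that (\ref{dev}) holds on $(0,t_1]$. Lift $\phi$ to the universal cover of $\mathcal N$ and put $\tau=\ln(t_1/t)$. Let $\mathcal C_\tau$ be the image under $\phi$ of a coordinate segment $0\le x^d\le3$. We estimate its length in two ways.

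By uniqueness, the solution is invariant under translations and reflections of $x^1,\dots,x^{d-1}$, so we may take $e_d=e_d^d\partial_d$. Equations (\ref{e}) and (\ref{dev}) give $e_d^d\gtrsim e^{-(1-q_d+C\eta)\tau}$. Since $|J_d|=|P_d|/e_d^d$,
\begin{equation}\label{up}
\mathrm{length}\,\mathcal C_\tau\lesssim e^{(1-q_d+C\eta)\tau}.
\end{equation}

Along each worldline $\dd\phi/\dd\tau=vV+O(\eta)$, where $V$ is a parallel unit field. Let $r$ be the distance from $\exp_p(-V(0))$ and let $F=\langle\nabla r,V\rangle$, so that $r=F=1$ initially. For $r\ge1$ the Hessian comparison theorem shows that $\mathrm{Hess}\,r$ is bounded and at least $\kappa(\pi-\dd r^2)$. Hence
\[
\frac{\dd F}{\dd\tau}\ge\kappa v(1-F^2)-C\eta,\qquad \frac{\dd r}{\dd\tau}\ge vF-C\eta .
\]
For small $\eta$ the region $r\ge1$, $F\ge1-2C\eta/(\kappa v)$ is invariant. It follows, with a new $C$, that $\mathcal C_\tau$ stays at distance at least $(v-C\eta)\tau$ from $p$.

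By the choice of $t_1$, the worldlines through the two ends of the segment remain in the domains of dependence of the slabs on which $\zeta$ is constant. There the solution is exactly Kasner. The ends of $\mathcal C_\tau$ therefore lie on two geodesic rays from $p$ which make an angle $\varepsilon$, and Rauch's comparison theorem gives
\[
\mathrm{length}\,\mathcal C_\tau\ge\frac\varepsilon\kappa\sinh\big(\kappa(v-C\eta)\tau\big).
\]
The constants $C$ do not depend on $\varepsilon$. For small $\eta$ this contradicts (\ref{up}) as $\tau\to\infty$, and we conclude as follows.

\begin{theorem}
A subcritical Kasner solution is stable if $q_{\max}+\Lambda v<1$. If $n\ge2$ and the sectional curvatures of $\pi$ are at most $-\kappa^2$, every Kasner solution with $q_{\max}+\kappa v>1$ is unstable. For constant curvature $-\kappa^2$ the two thresholds coincide.
\end{theorem}

Thus the whole subcritical range is stable for spheres, complex projective spaces and compact groups with their symmetric metrics, however strongly curved. In four dimensions the flat FRW model is stable whenever $\Lambda^2<2/3$. On the other hand, for a hyperbolic target with $\kappa^2>2/3$ \emph{no} subcritical solution is stable in four dimensions. Indeed positive exponents give $v^2\ge1-q_{\max}$, so that $\kappa^2v^2>\frac23(1-q_{\max})\ge(1-q_{\max})^2$.

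Hyperbolic targets describe a dilaton coupled exponentially to axions. For such systems Damour, Henneaux, Rendall and Weaver \cite{DHRW} already had inequalities of this type, and constructed analytic Kasner-like solutions from data on the singularity. That construction does not give stability under perturbations of Cauchy data. Linear perturbations of the FRW model were solved by Copeland, Lidsey and Wands \cite{CLW} in terms of Hankel functions of order $\kappa\sqrt{3/2}$. Our nonlinear threshold is the value at which this order equals one.

\section{$\sigma$-Inflation}

We return to the original metric $g=e^{2f}\tilde g$, with $m=4$, for a solution given by Theorem 1. Along a worldline $x=\mathrm{const}$ define the local scale factors $\tilde a=(\det g_t)^{1/6}$ and $a=e^f\tilde a$. Proper time is $\dd T=\pm e^fN\dd t$, the sign being the choice of time orientation. With $\beta=-\dd f(\Psi)$ and $\xi=\frac13-\beta$, the principal expansion rates of $g$ are $\pm(q_I-\beta)/(te^f)$, and
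\begin{equation}\label{a}
(\ln a)'=N\xi,\qquad \frac{\dd a}{\dd T}=\pm\,\xi\,\frac{\tilde a}{t},\qquad \Big(\ln\frac{\tilde a}t\Big)'=\frac N3-1 .
\end{equation}
By inflation we mean that $\dd a/\dd T$ is positive and increasing. The number of e-folds is the increase of $\ln a$.

Suppose that the model is positive. Then (\ref{conf}) and (\ref{low}) give $6\beta^2\le|\Psi|^2=W-|K|^2\le\frac23+Ct^{4\delta}$, that is,
\[
-Ct^{4\delta}\le\xi\le\tfrac23+Ct^{4\delta}.
\]
If $t$ decreases towards the future, $\ln a$ can grow by at most $Ct_0^{4\delta}$. If $t$ increases and there is inflation on $[t_1,t_2]$, then $\xi\tilde a/t$ is positive and increasing there. Writing $N_+=\sup N$, we get $\xi(t)\le\xi(t_2)(t/t_2)^{1-N_+/3}$ from (\ref{a}), and so
\begin{equation}\label{efold}
\ln\frac{a(t_2)}{a(t_1)}\le\frac{N_+\,\xi(t_2)}{1-N_+/3}\le1+Ct_0^{4\delta}.
\end{equation}

For any solution (\ref{Kas}), stable or not, $N=1$ and $0<\xi<2/3$, so there is strictly less than one e-fold. This bound is optimal. Take $\mathcal N=\mathbb R$, $\pi=\dd\phi^2$ and the FRW solution $\phi=v\ln t$. Any smooth $\xi$ with values in $(0,2/3)$ is realized by setting $v\,\dd f/\dd\phi=\xi-\frac13$, and the model with $A=e^{-2f}$ and $Bh=A(\pi-6\,\dd f^2)$ is positive. Choosing $\xi=(\frac23-\varepsilon)t^{2/3+\varepsilon}$ on $[t_1,1]$ gives inflation there, and the number of e-folds tends to one as $\varepsilon,t_1\to0$.

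Now drop positivity. Suppose that $f$ is convex on $(\mathcal N,\pi)$ with bounded gradient, and that $\beta\ge q_{\max}+\delta$ on the initial slice. By (\ref{low}),
\[
-\beta'=N\,\mathrm{Hess}f(\Psi,\Psi)+\dd f(\Psi')\ge-Ct^{4\delta}.
\]
For small $t_0$ it follows that $\beta\ge q_{\max}+\delta/2\ge\frac13+\delta/2$ on $(0,t_0]$. Taking the future to be the direction of decreasing $t$, we find from (\ref{a}) that
\[
-(\ln a)'\ge\frac\delta4,\qquad -\Big(\ln\frac{\dd a}{\dd T}\Big)'=1-\frac N3-\frac{\beta'}{\beta-1/3}\ge\frac12 .
\]
The two cases together give our last result.

\begin{theorem}
Let $m=4$ and consider the solutions of Theorem 1.

(i) In a positive model, each period of inflation on each worldline lasts at most $1+Ct_0^{4\delta}$ e-folds. For the solutions (\ref{Kas}) it lasts less than one e-fold, and this constant is optimal.

(ii) Suppose that $f$ is convex with bounded gradient, that $\beta\ge q_{\max}+\delta$ initially, and that $t_0$ is small enough in terms also of $\sup|\dd f|$. Then, as $t$ decreases from $t_0$ to $0$, the metric $g$ expands in every direction and inflates on every worldline, and both $a$ and $\dd a/\dd T$ tend to infinity.
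\end{theorem}

As an example, take Brans--Dicke theory with $n-1\ge1$ further massless fields,
\[
L=\Phi R-\frac\omega\Phi(\partial\Phi)^2-\sum_j(\partial\chi_j)^2,\qquad\omega>-\frac32 .
\]
Here $\pi=(6+4\omega)\dd f^2+e^{2f}\sum\dd\chi_j^2$ is hyperbolic with $\kappa^2=1/(6+4\omega)$. The function $f$ is a positive multiple of a Busemann function, so it is convex with bounded gradient. The FRW solution with constant $\chi_j$ and $f\to\infty$ as $t\to0$ has $\beta=\kappa v=(9+6\omega)^{-1/2}$. It inflates towards $t=0$ when $\beta>1/3$, and the threshold of Theorem 2 is $\beta=2/3$. Hence for $-9/8<\omega<0$ \emph{all sufficiently small inhomogeneous perturbations inflate by infinitely many e-folds}, while for $-3/2<\omega<-9/8$ the solution is unstable.

If the last term of $L$ is replaced by $\Phi$ times the Lagrangian of a wavemap into a round sphere, then $\pi$ is the product of a line and a sphere, $f$ is affine and $\Lambda=0$. Inflation is then stable in the same sense for all $-3/2<\omega<0$. At $\omega=-4/3$ the background has $a=e^{2T/3}$, which is the de Sitter solution of O'Hanlon and Tupper \cite{OT}. The exponential expansion without a potential sought in \cite{CM} thus occurs with a curved target, but only outside the positive class.

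For one field and homogeneous solutions this mechanism reduces to the pre-big bang inflation of Gasperini and Veneziano \cite{GV} and the gravity-driven inflation of Levin \cite{Lev}, who also discussed the difficulty of making it last and of ending it. The homogeneous solutions of the first example are in \cite{CLW}. What is added here is the optimal bound for arbitrary couplings and targets, and the nonlinear control of inhomogeneities.

We have not treated the borderline $q_{\max}+\Lambda v=1$, the sharpness of this condition for general targets, or an exit from inflation.

\end{document}
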